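\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\dd}{\mathrm d}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\lk}{\operatorname{lk}}
\title[Euler characteristic and rank]{Euler characteristic and rank\\
of convex projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

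\begin{document}

\begin{abstract}
Let $M=\Omega/\Gamma$ be a closed properly convex projective manifold of
dimension $2m$. We show that a single point of rank one forces the strict
Hopf inequality: if some point of $\Omega$ lies on no chord bounding a
half-triangle, then $(-1)^m\chi(M)>0$. The same holds if $\partial\Omega$
contains two linked $(m-1)$-cycles that cannot be joined by two boundary
segments. Nothing is assumed about the flats in the rest of the manifold.
The proof constructs square-integrable classes of middle degree from an
estimate that is uniform over all linear weights. This estimate also
gives $(-1)^m\chi(M)\geq0$ with no further hypothesis.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Hopf's problem on the Euler characteristic of a closed $2m$-manifold has
two parts. Nonpositive curvature, or just asphericity, is conjectured to
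give $(-1)^m\chi(M)\geq0$, and negative curvature is conjectured to give
\begin{equation}\label{eq:strict}
 (-1)^m\chi(M)>0.
\end{equation}
Inequality \eqref{eq:strict} is known for negatively curved
four-manifolds \cite{Chern} and for K\"ahler hyperbolic manifolds
\cite{Gromov}. For closed properly convex projective manifolds
$M=\Omega/\Gamma$, Tamburelli \cite{T1} proved the weak inequality in
dimension four. In that dimension it also follows from the Singer
conjecture, proved in \cite{OpenAI}. These results do not say when
$\chi(M)$ vanishes. Both cases occur: $\chi(M)=0$ when $\Omega$ is
reducible or symmetric of higher rank, while Riolo--Seppi--Slavich
\cite{RSS} realize every positive even integer in dimension four. The
simplicial volume is positive exactly when $\Omega$ is irreducible
\cite{T2}, so it does not detect the vanishing of $\chi$.

This paper relates the vanishing of $\chi(M)$ to the rank of $\Omega$, in
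every even dimension. Call $x,y\in\partial\Omega$ \emph{related} if there
is $z\in\partial\Omega$ with
\[
 [x,z]\cup[z,y]\subset\partial\Omega,
\]
degenerate segments being allowed. A \emph{chord} is an open segment
$(x,y)\subset\Omega$ with endpoints in $\partial\Omega$. It is
\emph{singular} if its endpoints are related. In that case $x,y,z$ span a
half-triangle, the projective counterpart of a flat half-plane
\cite{Islam}. A point of $\Omega$ has \emph{rank one} if no singular
chord passes through it.

\begin{maintheorem}\label{thm:A}
Let $M=\Omega/\Gamma$ be a closed properly convex real projective
manifold of dimension $n=2m\geq2$. If $\Omega$ has a point of rank one,
then $(-1)^m\chi(M)>0$. More precisely, $(-1)^m\chi(M)\geq0$ always
holds, and if $\chi(M)=0$, then:
\begin{enumerate}
\item for every continuous map $f:\partial\Omega\to\partial\Omega$, some
point $x$ is related to $f(x)$;
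\item the singular chords cover $\Omega$, and they form a subset of
topological dimension at least $n-1$ in the space of chords.
\end{enumerate}
\end{maintheorem}

The hypothesis concerns only the geodesics through one point. It is
comparable to the theorem of Connell--Wang \cite{CW} that a closed
nonpositively curved manifold with one point of negative curvature has
positive simplicial volume. No hyperbolicity or relative hyperbolicity of
$\Gamma$ is assumed, and the proof does not use the sign of a
Gauss--Bonnet integrand.

\subsection*{Linking at infinity}

The second criterion involves only a small part of the boundary. Since
$\partial\Omega$ is a sphere of dimension $2m-1$, two disjoint reduced
$(m-1)$-cycles in it have a linking number.

\begin{maintheorem}\label{thm:B}
Let $M$ be as in Theorem~\ref{thm:A}. Suppose that $\partial\Omega$
contains reduced $(m-1)$-cycles $A,B$ with $\lk(A,B)\neq0$, such that no
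point of $A$ is related to a point of $B$. Then $(-1)^m\chi(M)>0$.
\end{maintheorem}

Let $T\subset\partial\Omega$ be the union of the nondegenerate closed
segments contained in $\partial\Omega$.

\begin{maincorollary}\label{cor:C}
Each of the following conditions implies \eqref{eq:strict}.
\begin{enumerate}
\item The singular chords lie in a countable union of proper projective
subspaces.
\item The topological dimension of $T$ is less than $m$.
\item Some compact subset of $\partial\Omega\setminus T$ has nonzero
reduced real \v Cech cohomology in a degree $\geq m-1$. For instance,
$\partial\Omega\setminus T$ contains an $(m-1)$-sphere.
\end{enumerate}
\end{maincorollary}

Strictly convex domains satisfy all three conditions. In view of Zimmer's
rank rigidity theorem \cite{Zimmer}, it is natural to expect that
$\chi(M)=0$ only if $\Omega$ is reducible or symmetric of higher rank. We
do not prove this classification. Theorems~\ref{thm:A} and~\ref{thm:B}
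reduce it to a question about boundary segments: it would suffice to
show that no other divisible domain satisfies conclusion (1) of
Theorem~\ref{thm:A}.

The idea of twisting by exterior powers of the holonomy and using the
Cheng--Yau metric comes from \cite{T1}, which builds on Akagawa's
Kodaira--Nakano theory for Hessian metrics \cite{Akagawa}. We work in an
affine chart of $\Omega$ instead of on the cone. There the Hessian metric
does not change when a linear function is added to its potential. As a
result, the equation $\dd a=b$ can be solved above the middle degree with
one constant for all weights $e^{-\langle\xi,x\rangle}$. For large $\xi$,
this extends a chain of dimension $m$ to a square-integrable cycle, and
the added part is concentrated near prescribed supporting hyperplanes.
We make the same construction in the dual domain. The two added parts
can interact only across related pairs of boundary points. When such
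pairs are avoided, a topological intersection number survives in
$L^2$-cohomology.

The change of weight in Section~\ref{sec:estimate} is the argument of
Donnelly--Fefferman \cite{DF}, in the spirit of Berndtsson--Charpentier
\cite{BC}. Localizing by large convex weights goes back to H\"ormander
\cite{Hormander}. Theorem~\ref{thm:B} was suggested by the topological
lower bounds of Adiprasito--Nevo--Samper \cite{ANS} for the $g$-numbers
of simplicial polytopes.

\subsection*{Organization of the paper}

Section~\ref{sec:chart} describes the invariant metrics in an affine
chart. Section~\ref{sec:estimate} proves the weighted estimate and
identifies $\chi(M)$ with a von Neumann dimension.
Section~\ref{sec:chains} attaches closed forms to chains, and
Section~\ref{sec:euler} proves the main results.
Appendix~\ref{app:Nakano} translates Nakano's inequality into real
coordinates.

\section{The Cheng--Yau metric in an affine chart}\label{sec:chart}

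Throughout, $n=2m$ and $N=n+1$. Passing to the orientation cover leaves
$\Omega$ unchanged and multiplies $\chi$ by one or two, so we assume that
$M$ is oriented. Realize $\Omega$ as a bounded convex open subset of
$\R^n$ containing $0$. Let $V=\R\oplus\R^n$, with first coordinate $x^0$,
and put
\[
 \tilde x=(1,x),\qquad \C=\{t\tilde x:\ t>0,\ x\in\Omega\}.
\]
We identify $\Gamma$ with its lift to $\mathrm{SL}(V)$ preserving $\C$
\cite[Section~1]{T1}. The symbol $\asymp$ means equality up to a factor
bounded above and below by positive constants depending only on $M$ and
the chart.

\subsection{The potential}

By Cheng--Yau \cite{CY}, there is a unique smooth function $\phi$ on $\C$
such that $D^2\phi$ is a complete Riemannian metric and
$\det D^2\phi=e^{2\phi}$. It is $\Gamma$-invariant and satisfies
$\phi(tv)=\phi(v)-N\log t$; see \cite[Section~1]{T1}. Hence the metric
$G=D^2\phi/N$ is invariant under $\Gamma\times\R_{>0}$, and
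\begin{equation}\label{eq:Euler}
 G_v(v,\cdot)=-\dd\phi_v/N,\qquad G_v(v,v)=1.
\end{equation}
On $\Omega$ define
\[
 \tau(x)=\phi(\tilde x)/N,\qquad g=D^2\tau.
\]
Thus $g_x$ is the restriction of $G_{\tilde x}$ to $\R^n$. The map
$x\mapsto e^{\tau(x)}\tilde x$ identifies $\Omega$ equivariantly with
$\{\phi=0\}$. By \eqref{eq:Euler}, the induced metric is
$k=g-\dd\tau^2$. It descends to $M$ and is therefore complete.

Since $\Gamma\times\R_{>0}$ acts cocompactly on $\C$, there is
$\kappa\in(0,1)$ such that
\begin{equation}\label{eq:kappa}
 v\in\C,\quad |u|_{G_v}\leq\kappa\quad\Longrightarrow\quad v+u\in\C.
\end{equation}
Set $\vartheta=\sqrt{1-\kappa^2}<1$.

\begin{lemma}\label{lem:metric}
One has $|\dd\tau|_g\leq\vartheta$. Moreover $g\asymp k$ and
$\det g\asymp e^{2N\tau}$, and in the splitting
$V=\R\tilde x\oplus\R^n$ one has $G_{\tilde x}\asymp1\oplus g_x$. In
particular, $g$ is complete.
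\end{lemma}

\begin{proof}
The functional $x^0$ is positive on $\C$ and equals $1$ at $\tilde x$.
By \eqref{eq:kappa}, its $G_{\tilde x}$-norm is at most $1/\kappa$. The
unit vector $\tilde x$ is therefore at distance at least $\kappa$ from
$\ker x^0=\R^n$. Its orthogonal projection to $\R^n$ has length
$|\dd\tau|_g$ by \eqref{eq:Euler}. This gives $|\dd\tau|_g\leq\vartheta$,
and so $\kappa^2g\leq k\leq g$. In the unimodular basis
$(\tilde x,e_1,\dots,e_n)$, the matrix of $G_{\tilde x}$ is
\[
 \begin{pmatrix}1&-\dd\tau\\-\dd\tau&g\end{pmatrix}.
\]
It lies between $(1-\vartheta)(1\oplus g)$ and $(1+\vartheta)(1\oplus g)$.
Its determinant is $N^{-N}e^{2N\tau}$ by the Monge--Amp\`ere equation.
\end{proof}

\subsection{The coefficient bundle}

Let $W=\Lambda^{m+1}V^*$, with dual $\check W=\Lambda^{m+1}V$. Over
$x\in\Omega$, give these spaces the inner products induced by $G$ at
$e^{\tau(x)}\tilde x$. Together with $k$, they define $\Gamma$-invariant
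$L^2$-norms $\|\cdot\|$ on $W$-valued and $\check W$-valued forms on
$\Omega$. Let $\D^q$ be the space of $W$-valued $q$-forms $a$ such that
$a$ and the distribution $\dd a$ are in $L^2$. Define $\check\D^q$
likewise.

A \emph{double $(p,q)$-form} is a $q$-form on $\Omega$ with values in the
constant space $\Lambda^p(\R^n)^*$. Its pointwise norm $|\cdot|_g$ uses
$g$ in both factors. The coframe dual to $(\tilde x,e_1,\dots,e_n)$ is
\[
 \theta^0=e^0,\qquad\theta^i=e^i-x^ie^0,
\]
where $(e^0,\dots,e^n)$ is the standard basis of $V^*$. Write a
$W$-valued $q$-form as
\[
 a=\sum_{|I|=m+1}\theta^I\otimes a'_I
   +\sum_{|J|=m}(\theta^0\wedge\theta^J)\otimes a''_J,
 \qquad I,J\subset\{1,\dots,n\}.
\]
This defines double forms $a'$ and $a''$, of bidegrees $(m+1,q)$ and
$(m,q)$.

\begin{lemma}\label{lem:norm}
Pointwise on $\Omega$,
\begin{equation}\label{eq:norm}
 |a|^2\,\dd\vol_k\asymp
 \bigl(|a'|_g^2+|a''|_g^2\bigr)\,e^{\tau}\det g\,\dd x.
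\end{equation}
There is a bundle map $S$, bounded with respect to $g$, such that
\begin{equation}\label{eq:triangular}
 (\dd a)'=\dd a',\qquad(\dd a)''=\dd a''-Sa'.
\end{equation}
\end{lemma}

\begin{proof}
Moving from $\tilde x$ to $e^\tau\tilde x$ multiplies the norm of a fixed
covector by $e^\tau$. By Lemma~\ref{lem:metric},
\[
 |a|^2\asymp e^{2(m+1)\tau}\bigl(|a'|_g^2+|a''|_g^2\bigr),\qquad
 \dd\vol_k\asymp\sqrt{\det g}\,\dd x\asymp e^{-N\tau}\det g\,\dd x.
\]
Since $2(m+1)-N=1$, this gives \eqref{eq:norm}. The elements
$\theta^0\wedge\theta^J=e^0\wedge e^J$ are constant, and
$\dd\theta^i=-\theta^0\otimes\dd x^i$. Thus \eqref{eq:triangular} holds
with $S=\sum_i\iota(e_i)\otimes(\dd x^i\wedge\cdot)$, where the
contraction acts on the coefficient. This map is bounded because
$\sum_ie_i\otimes\dd x^i$ is the identity tensor.
\end{proof}

\subsection{The dual domain}

Identify $\xi\in\R^n$ with the functional $x^0-\langle\xi,\cdot\rangle$
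on $V$. The projectivized dual cone then becomes the polar domain
\[
 \Omega^*=\{\xi:\ \langle\xi,x\rangle<1
 \text{ for all }x\in\overline\Omega\},
\]
which is bounded and contains $0$. Vinberg's duality map \cite{Vinberg}
is a $\Gamma$-equivariant diffeomorphism $\Omega\to\Omega^*$, written
$x\mapsto x^*$. In particular, the preceding constructions apply to
$\Omega^*$, with $\check W$ in place of $W$. We transport forms from
$\Omega^*$ to $\Omega$ by this map. The two resulting $L^2$-norms on
$\check W$-valued forms are equivalent, because both come from metrics on
the compact manifold $M$.

\begin{lemma}\label{lem:support}
If $x\to\partial\Omega$, then $\langle x^*,x\rangle\to1$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the functional corresponding to $x^*$. It is positive on
$\overline\C\setminus\{0\}$. By equivariance and cocompactness, there is
$c>0$ independent of $x$ such that
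\[
 \lambda(u)\geq c\,\lambda(\tilde x)\,|u|_{G_{\tilde x}}
 \qquad(u\in\overline\C).
\]
Take $u=(1,0)$ and put $t=\kappa/|u|_{G_{\tilde x}}$. Then
$0<1-\langle x^*,x\rangle\leq t/(c\kappa)$. By \eqref{eq:kappa},
$\tilde x-tu\in\C$, that is, $t<1$ and $x\in(1-t)\Omega$. Hence $t\to0$
as $x\to\partial\Omega$.
\end{proof}

\section{A weighted estimate}\label{sec:estimate}

The goal of this section is to solve $\dd a=b$ above the middle degree,
with a constant that does not depend on a linear weight.

\subsection{Double forms}

For $\xi\in\R^n$ and a double form $u$, put
\[
 [u]_\xi^2=\int_\Omega|u|_g^2\,
 e^{\tau-2\langle\xi,x\rangle}\det g\,\dd x.
\]

\begin{lemma}\label{lem:double}
Let $p+q\geq n+1$. Every closed double $(p,q)$-form $v$ with
$[v]_\xi<\infty$ can be written as $v=\dd u$ with
$[u]_\xi\leq(1-\vartheta)^{-1}[v]_\xi$.
\end{lemma}

\begin{proof}
The function $\psi=\tau+2\langle\xi,x\rangle$ has Hessian $g$. Let
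$\|\cdot\|_\psi$ be the $L^2$-norm for the measure
$e^{-\psi}\det g\,\dd x$, and take adjoints with respect to it. Nakano's
inequality, recalled in Appendix~\ref{app:Nakano}, gives
\begin{equation}\label{eq:Nakano}
 \|\dd\alpha\|_\psi^2+\|\dd^*\alpha\|_\psi^2
 \geq(p+q-n)\|\alpha\|_\psi^2
\end{equation}
for smooth compactly supported double $(p,q)$-forms $\alpha$. Consider
$\dd_\tau=e^\tau\dd\,e^{-\tau}=\dd-\dd\tau\wedge$. Pointwise,
\[
 |\dd\tau\wedge\alpha|_g^2+|(\dd\tau\wedge)^*\alpha|_g^2
 =|\dd\tau|_g^2\,|\alpha|_g^2\leq\vartheta^2|\alpha|_g^2.
\]
The triangle inequality and \eqref{eq:Nakano} therefore give
\[
 \bigl(\|\dd_\tau\alpha\|_\psi^2+\|\dd_\tau^*\alpha\|_\psi^2\bigr)^{1/2}
 \geq(1-\vartheta)\|\alpha\|_\psi.
\]
As $g$ is complete, compactly supported smooth forms are dense in
$\operatorname{Dom}\dd_\tau\cap\operatorname{Dom}\dd_\tau^*$ for the
graph norm, so the inequality holds on that space. By the usual
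Hahn--Banach argument \cite[Chapter~VIII, \S\S1--3]{Demailly}, every
$\dd_\tau$-closed $\beta$ with $\|\beta\|_\psi<\infty$ has a
$\dd_\tau$-primitive of norm at most $(1-\vartheta)^{-1}\|\beta\|_\psi$.
Apply this to $\beta=e^\tau v$, and note that
$\|e^\tau\cdot\|_\psi=[\,\cdot\,]_\xi$.
\end{proof}

\subsection{Forms with flat coefficients}

\begin{proposition}\label{prop:solve}
There is a constant $C$ with the following property. If $q\geq m+1$,
$\xi\in\R^n$, and $b\in\D^q$ is closed, then $b=\dd a$ for some
$a\in\D^{q-1}$ with
\[
 \|e^{-\langle\xi,x\rangle}a\|\leq C\,\|e^{-\langle\xi,x\rangle}b\|.
\]
The same holds in $\check\D$ for the weights $e^{-\langle x^*,y\rangle}$,
$y\in\R^n$.
\end{proposition}

\begin{proof}
By \eqref{eq:triangular}, the double form $b'$ is closed.
Lemma~\ref{lem:double} gives $u$ with $\dd u=b'$. Let $a_1$ be the
$W$-valued form with $a_1'=u$ and $a_1''=0$. The closed form $b-\dd a_1$
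has components $0$ and $b''+Su$. By \eqref{eq:triangular} again,
$b''+Su$ is a closed double form. Its bidegree is $(m,q)$, and
$m+q\geq n+1$. Lemma~\ref{lem:double} gives $v$ with $\dd v=b''+Su$.

The form $a$ with $a'=u$ and $a''=v$ satisfies $\dd a=b$. The estimate
follows from \eqref{eq:norm}, the boundedness of $S$, and the two bounds
supplied by Lemma~\ref{lem:double}. None of these constants depends on
$\xi$. For fixed $\xi$ the weight is bounded above and below on $\Omega$,
so $a\in\D^{q-1}$. The last assertion is the first one applied to
$\Omega^*$.
\end{proof}

\subsection{The middle degree}

For $a\in\D^q$ and $b\in\check\D^{n-q}$, write
\[
 \mathcal I(a\otimes b)=\int_\Omega a\wedge b,
\]
the coefficients being paired by evaluation. Since $k$ is complete,
Stokes' formula holds for these forms. Thus $\mathcal I\circ\dd=0$ on the
tensor product complex $\D\otimes\check\D$.

\begin{corollary}\label{cor:index}
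One has $(-1)^m\chi(M)\geq0$. If $\chi(M)=0$, then
$\mathcal I(a\otimes b)=0$ for all closed $a\in\D^m$ and
$b\in\check\D^m$.
\end{corollary}

\begin{proof}
Let $\mathcal H^q$ be the space of closed and coclosed $W$-valued $L^2$
$q$-forms on $\Omega$. By completeness it is orthogonal to
$\dd\D^{q-1}$. Proposition~\ref{prop:solve} with $\xi=0$ therefore gives
$\mathcal H^q=0$ for $q>m$, and the same holds for $\check W$. The Hodge
star and the fiber metric identify $\mathcal H^q$ with the corresponding
space of $\check W$-valued $(n-q)$-forms. Hence $\mathcal H^q=0$ for
$q<m$ as well.

Consider the flat bundle over $M$ with fiber $W$. On it, the operator
$\dd+\dd^*$ from even to odd forms has index $\dim W\cdot\chi(M)$.
Atiyah's $L^2$-index theorem \cite{Atiyah} gives
\[
 (-1)^m\binom{2m+1}{m+1}\chi(M)=\dim_\Gamma\mathcal H^m\geq0.
\]
If $\chi(M)=0$, then $\mathcal H^m=0$, since the von Neumann dimension is
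faithful. By the Hodge--Kodaira decomposition, every closed $a\in\D^m$ is
then an $L^2$-limit of differentials of compactly supported forms. These
pair to zero with every closed $b$.
\end{proof}

\section{Closed forms attached to chains}\label{sec:chains}

To show that $\chi(M)\neq0$, we must produce closed forms that pair
nontrivially. We control them with the weights
\[
 \rho_x(z)=\langle x^*,z-x\rangle,\qquad
 \check\rho_y(z)=\langle z^*-y^*,y\rangle,\qquad x,y,z\in\Omega.
\]

\subsection{Pushing low-dimensional cells to infinity}

Tile $\R^n$ by cubes of side $\ell$, and fix a smooth probability density
supported in the ball of radius $\ell$. Convolving it with the current of
an oriented $j$-cell $\sigma$ gives a smooth $(n-j)$-form $\omega_\sigma$,
supported in the $\ell$-neighborhood of $\sigma$. We extend linearly to
real chains and choose the signs so that
$\dd\omega_\sigma=\omega_{\partial\sigma}$.

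Call a finite subcomplex $K$ of the tiling \emph{$\delta$-fine} if the
closed $\ell$-neighborhood of each of its cells lies in $\Omega$, and
both $z$ and $z^*$ vary by at most $\delta$ on it. Given a compact subset
of $\Omega$, the cubes meeting it generate a $\delta$-fine complex once
$\ell$ is small. Fix $w\in W$ and $\check w\in\check W$ with
$\langle w,\check w\rangle=1$, and define chain maps
\[
 E\sigma=w\otimes\omega_\sigma,\qquad
 \check E\sigma=\check w\otimes\omega_\sigma
\]
from $C_j(K)$ to $\D^{n-j}$ and $\check\D^{n-j}$.

\begin{lemma}\label{lem:push}
There is a constant $L$, depending only on $\Omega\subset\R^n$, with the
following property. Let $K$ be $\delta$-fine. For every $t>0$ there are
linear maps $h:C_j(K)\to\D^{n-j-1}$, zero for $j\geq m$, such that:
\begin{enumerate}
\item the chain map $P=E-\dd h-h\partial$ vanishes on $C_j(K)$ for
$j<m$;
\item for every cell $\sigma$, every $x\in\sigma$, and every
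$a\in\{E\sigma,h\sigma,P\sigma\}$,
\[
 \|e^{-t\rho_x}a\|\leq C_K\,e^{L\delta t},
\]
where $C_K$ does not depend on $t$.
\end{enumerate}
There are maps $\check h,\check P$ into $\check\D$ with the same
properties, for $\check E$ and the weights $\check\rho_x$.
\end{lemma}

\begin{proof}
Since $\Omega$ and $\Omega^*$ are bounded, there is $L_0$ such that for
$x,x'$ in a cell $\sigma$,
\begin{equation}\label{eq:osc}
 |\rho_x-\rho_{x'}|\leq L_0\delta\ \text{ on }\Omega,\qquad
 |\rho_x|\leq L_0\delta\ \text{ on }\operatorname{supp}\omega_\sigma.
\end{equation}
The second inequality gives the estimate for $E\sigma$.

We define $h$ by induction on the dimension $j\leq m-1$ of $\sigma$, so
that $\dd h\sigma=E\sigma-h\partial\sigma$. The right-hand side is closed
by the inductive hypothesis; for $j=0$ it is a form of top degree. Its
degree is $n-j\geq m+1$. Choose $x\in\sigma$, and let $h\sigma$ be the
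primitive given by Proposition~\ref{prop:solve} with $\xi=tx^*$. The
functions $t\rho_x$ and $\langle\xi,\cdot\rangle$ differ by a constant,
so
\[
 \|e^{-t\rho_x}h\sigma\|
 \leq C\|e^{-t\rho_x}E\sigma\|
   +C\sum_{\sigma'}\|e^{-t\rho_x}h\sigma'\|,
\]
where $\sigma'$ runs over the facets of $\sigma$. By \eqref{eq:osc},
moving $x$ within $\sigma$ changes each norm by a factor of at most
$e^{L_0\delta t}$. Each step of the induction thus raises the exponent by
at most $2L_0\delta t$, and the other constants do not involve $t$. This
proves the estimate for $h\sigma$.

Finally, $P\sigma$ equals $0$, $E\sigma-h\partial\sigma$, or $E\sigma$,
according as $\dim\sigma$ is less than, equal to, or greater than $m$. So
it satisfies the estimate too. The dual construction uses the last
assertion of Proposition~\ref{prop:solve}.
\end{proof}

If $\sigma$ is an $m$-cell, then $\dd P\sigma=P\partial\sigma=0$. Thus
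$P$ and $\check P$ send every $m$-chain to a closed form.

\subsection{Separation of the weights}

Let $U\subset\partial\Omega\times\partial\Omega$ be the set of pairs that
are not related. It is open, and every pair in $U$ bounds a chord. The
next lemma is where half-triangles enter.

\begin{lemma}\label{lem:separate}
Let $Z\subset U$ be compact. There are $\varepsilon>0$ and a neighborhood
$O$ of $Z$ in $\R^n\times\R^n$ such that
\[
 \rho_x(z)+\check\rho_y(z)\leq-\varepsilon
 \qquad\text{for all }(x,y)\in O\cap(\Omega\times\Omega)
 \text{ and }z\in\Omega.
\]
\end{lemma}

\begin{proof}
Otherwise there are $x_i,y_i,z_i\in\Omega$ with $(x_i,y_i)\to(x,y)\in Z$
and
\[
 \langle x_i^*,z_i\rangle+\langle z_i^*,y_i\rangle
 \geq\langle x_i^*,x_i\rangle+\langle y_i^*,y_i\rangle-1/i.
\]
Pass to a subsequence on which $x_i^*\to\xi$, $z_i\to z$, and
$z_i^*\to\zeta$. By Lemma~\ref{lem:support}, the right-hand side tends to
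$2$. Both terms on the left are at most $1$, so
$\langle\xi,z\rangle=\langle\zeta,y\rangle=1$. In particular
$z\in\partial\Omega$, and Lemma~\ref{lem:support} gives
$\langle\xi,x\rangle=\langle\zeta,z\rangle=1$. Hence $x,z$ lie on one
supporting hyperplane of $\Omega$, and $z,y$ lie on another. So $x$ and
$y$ are related, a contradiction.
\end{proof}

\section{The Euler characteristic}\label{sec:euler}

\subsection{Cycles of nonsingular chords}

The direction of a chord defines a map
\[
 \gamma(x,y)=\frac{x-y}{|x-y|}\in S^{n-1},
\]
which makes sense on the complement of the diagonal
$\Delta\subset\R^n\times\R^n$.

\begin{theorem}\label{thm:degree}
If $\chi(M)=0$, then $\gamma_*:H_{n-1}(U;\R)\to H_{n-1}(S^{n-1};\R)$ is
zero.
\end{theorem}

\begin{proof}
Let $Z$ be an $(n-1)$-cycle in $U$, and let $d\in\R$ be the degree of
$\gamma$ on it. Apply Lemma~\ref{lem:separate} to its support, and shrink
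$O$ so that its closure misses $\Delta$. Choose $s<1$ so close to $1$
that the rescaled cycle $sZ$ lies in $O$. It lies in $\Omega\times\Omega$
and bounds a chain there. Fix $\delta>0$ with $2L\delta<\varepsilon$.

For a small enough mesh, cellular approximation gives a $\delta$-fine
complex $K$ and a cellular $n$-chain $Y$ in $K\times K$, such that
$\partial Y$ lies in $O$ and is homologous to $sZ$ there. We regard $Y$
as an element of $C_*(K)\otimes C_*(K)$. As $n$ is even, a cell $\sigma$
and the form $\omega_\sigma$ have degrees of the same parity. So the usual
sign rules for tensor products of chains and of forms agree.

Smoothing $Y$ with the product density gives a form on $\R^n\times\R^n$,
and $\mathcal I((E\otimes\check E)Y)$ is, up to sign, the integral of
this form over $\Delta$. For a small mesh, the smoothing of $\partial Y$
stays away from $\Delta$. The integral is then the intersection number of
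$Y$ with $\Delta$, so
\begin{equation}\label{eq:intersection}
 \mathcal I\bigl((E\otimes\check E)Y\bigr)=\pm d.
\end{equation}

From now on $K$ and $Y$ are fixed. Apply Lemma~\ref{lem:push} with a
parameter $t$, and put $H=h\otimes\check E+P\otimes\check h$. Then
\begin{equation}\label{eq:homotopy}
 E\otimes\check E-P\otimes\check P=\dd H+H\partial.
\end{equation}
A cell $\sigma\otimes\sigma'$ of $Y$ has $\dim\sigma+\dim\sigma'=2m$. It
is killed by $P\otimes\check P$ unless both dimensions equal $m$, and in
that case $P\sigma$ and $\check P\sigma'$ are closed.
Corollary~\ref{cor:index} gives $\mathcal I((P\otimes\check P)Y)=0$.
Since $\mathcal I\circ\dd=0$, equations \eqref{eq:intersection} and
\eqref{eq:homotopy} yield
\[
 \pm d=\mathcal I(H\partial Y).
\]

The right-hand side is a linear combination, with coefficients
independent of $t$, of integrals $\int a\wedge b$. Here $(a,b)$ is
$(h\sigma,\check E\sigma')$ or $(P\sigma,\check h\sigma')$, and
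$\sigma\times\sigma'$ is a cell of $\partial Y$. Choose
$(x,y)\in\sigma\times\sigma'\subset O$. By the Cauchy--Schwarz
inequality and Lemmas~\ref{lem:push} and~\ref{lem:separate},
\begin{equation}\label{eq:small}
 \Bigl|\int_\Omega a\wedge b\Bigr|
 \leq\sup_\Omega e^{t(\rho_x+\check\rho_y)}\,
 \|e^{-t\rho_x}a\|\,\|e^{-t\check\rho_y}b\|
 \leq C_K^2\,e^{(2L\delta-\varepsilon)t}.
\end{equation}
Letting $t\to\infty$ gives $d=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The weak inequality is Corollary~\ref{cor:index}. Assume that
$\chi(M)=0$.

If (1) fails for $f$, then the graph of $f$ is an $(n-1)$-cycle in $U$.
Because $0\in\Omega$ and $f$ has no fixed point, the vectors $x-rf(x)$
are nonzero for $x\in\partial\Omega$ and $0\leq r\leq1$. Hence $\gamma$
has degree one on the graph, contrary to Theorem~\ref{thm:degree}.

Given $o\in\Omega$, apply (1) to the map exchanging the two ends of each
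chord through $o$. This produces a singular chord through $o$. So the
singular chords cover $\Omega$, and no point has rank one.

The oriented chords form a manifold $\mathcal G$ of dimension $2n-2$,
namely an open subset of the orientable manifold of oriented lines in
$\R^n$. The singular ones form the closed subset
$\mathcal S=\mathcal G\setminus U$. If $\dim\mathcal S\leq n-2$, then
Alexander duality gives
\[
 H_{n-1}(\mathcal G,U;\R)\cong\check H_c^{n-1}(\mathcal S;\R)=0.
\]
The sphere of oriented chords through $0$ is then homologous in
$\mathcal G$ to a cycle in $U$. But $\gamma$ has degree one on this
sphere, which again contradicts Theorem~\ref{thm:degree}.
\end{proof}

\subsection{Linked cycles}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We write $A$ and $B$ also for the supports of the cycles. Let
$\widehat A,\widehat B\subset\overline\Omega$ be the cones over them with
vertex $0$. We claim that there is $\varepsilon>0$ such that, for all
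$x\in\Omega$ near $A$ and $y\in\Omega$ near $B$,
\begin{equation}\label{eq:three}
 \rho_x+\check\rho_y\leq-\varepsilon\ \text{on }\Omega,\qquad
 \rho_x\leq-\varepsilon\ \text{near }\widehat B,\qquad
 \check\rho_y\leq-\varepsilon\ \text{near }\widehat A.
\end{equation}
The first inequality is Lemma~\ref{lem:separate} for $A\times B$. For the
other two, take limits as in the proof of that lemma. If the second
fails, there are $x\in A$, $z\in\widehat B$, and
$\xi\in\overline{\Omega^*}$ with
$\langle\xi,x\rangle=\langle\xi,z\rangle=1$. Then $z\in B$ and
$[x,z]\subset\partial\Omega$, which is excluded. If the third fails,
there are $y\in B$ and $z_i\to z\in\widehat A$ with $z_i^*\to\zeta$ and
$\langle\zeta,y\rangle=1$. Then $\zeta\notin\Omega^*$, so $z\notin\Omega$
and hence $z\in A$. Lemma~\ref{lem:support} gives
$\langle\zeta,z\rangle=1$. Thus $[z,y]\subset\partial\Omega$, which is
also excluded.

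Fix $\delta$ with $2L\delta<\varepsilon$, and choose $s<1$ close to $1$.
Approximate the cone chains $s\widehat A$ and $s\widehat B$ by cellular
$m$-chains $c$ and $c'$ in a $\delta$-fine complex $K$. For a small mesh,
\eqref{eq:three} applies to $x\in\partial c$ and $y\in\partial c'$, its
last two inequalities hold on the supports of $\omega_{c'}$ and
$\omega_c$ respectively, and
\[
 \int_\Omega Ec\wedge\check Ec'=\pm\lk(A,B).
\]
The forms $Pc=Ec-h\partial c$ and
$\check Pc'=\check Ec'-\check h\partial c'$ are closed, and
\[
 \int Pc\wedge\check Pc'
 =\pm\lk(A,B)-\int h\partial c\wedge\check Ec'
 -\int Ec\wedge\check h\partial c'
 +\int h\partial c\wedge\check h\partial c'.
\]
By Lemma~\ref{lem:push} and the last two inequalities in
\eqref{eq:three}, the two middle terms are
$O(e^{(L\delta-\varepsilon)t})$. The last term tends to zero as in
\eqref{eq:small}. For large $t$ the pairing is therefore nonzero, and
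Corollary~\ref{cor:index} gives $(-1)^m\chi(M)>0$.
\end{proof}

\subsection{The set of boundary segments}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Countably many proper subspaces cannot cover $\Omega$, so in case (1)
there is a point of rank one.

Both endpoints of a singular chord lie in $T$. In case (2), the product
theorem for dimension gives
$\dim\mathcal S\leq\dim(T\times T)\leq n-2$, and Theorem~\ref{thm:A}
applies.

In case (3), let $X$ be the compact set and $j\geq m-1$ the degree. We
first reduce to $j=m-1$. Suppose that $j\geq m$, and fix a nonzero class.
By continuity of \v Cech cohomology, we may replace $X$ by a minimal
closed subset on which the class is nonzero. Write $X=X_1\cup X_2$ with
$X_1,X_2$ proper and closed. The class vanishes on both, so the
Mayer--Vietoris sequence shows that $X_1\cap X_2$ has nonzero reduced
cohomology in degree $j-1$. Repeating this, we reach $j=m-1$.

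Now Alexander duality in the sphere $\partial\Omega$ gives a reduced
$(m-1)$-cycle $B$ in $\partial\Omega\setminus X$ that does not bound
there. A point outside $T$ is related only to itself, so
$X\times B\subset U$. As $U$ is open, $X$ has a compact polyhedral
neighborhood $X'$, for some triangulation of the sphere, with
$X'\times B\subset U$. The cycle $B$ does not bound in
$\partial\Omega\setminus X'$. By Alexander duality it has nonzero linking
number with some cycle $A$ in $X'$, and Theorem~\ref{thm:B} applies.
\end{proof}

\appendix
\section{Nakano's inequality for double forms}\label{app:Nakano}

Let $(X,\omega)$ be a K\"ahler manifold of complex dimension $n$, and let
$\mathcal L$ be a Hermitian holomorphic line bundle with
$i\Theta(\mathcal L)=\omega$. The Bochner--Kodaira--Nakano identity
\cite[Chapter~VII, \S1]{Demailly} reads $\Delta''=\Delta'+(p+q-n)$ on
$\mathcal L$-valued $(p,q)$-forms. Hence, for compactly supported forms,
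\begin{equation}\label{eq:complex}
 \|\bar\partial\alpha\|^2+\|\bar\partial^*\alpha\|^2
 \geq(p+q-n)\|\alpha\|^2.
\end{equation}

Let $\psi$ be a function on $\Omega$ with Hessian $g>0$. Take
\[
 X=\{z\in\mathbb C^n:\ z+\bar z\in\Omega\}/i\mathbb Z^n,\qquad
 x=z+\bar z,\qquad
 \omega=i\partial\bar\partial\psi
       =i\sum g_{jk}\,\dd z^j\wedge\dd\bar z^k.
\]
Let $\mathcal L$ be trivial with metric $e^{-\psi}$, so that
$i\Theta(\mathcal L)=\omega$. To a double form
$\sum\alpha_{IJ}(x)\,e^I\otimes\dd x^J$ associate the form
$\sum\alpha_{IJ}(x)\,\dd z^I\wedge\dd\bar z^J$ on $X$. This preserves
pointwise norms and compactness of supports, and it turns $\dd$ into
$(-1)^p\bar\partial$. After complexification, its image consists of all
forms invariant under imaginary translations. The operator
$\bar\partial^*$ preserves this space, so it corresponds to
$(-1)^p\dd^*$. The volume form of $\omega$ pushes forward to a constant
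multiple of $\det g\,\dd x$. Thus \eqref{eq:complex} restricts to
\eqref{eq:Nakano}.

\end{document}
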